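\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{definition}[subsection]{Definition}

\newcommand{\br}{\mathbb R}
\newcommand{\bc}{\mathbb C}
\newcommand{\bh}{\mathbb H}
\newcommand{\bo}{\mathbb O}
\newcommand{\bk}{\mathbb K}
\newcommand{\cv}{\mathcal V}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\Herm}{\operatorname{Herm}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\claim}[1]{\smallskip\noindent{\bf Claim #1.}}

\begin{document}

\title{Circular geodesics and two--point homogeneous geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

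\begin{abstract}
By Beltrami's theorem, a Riemannian metric whose geodesics are straight lines
in some chart has constant curvature. We solve the corresponding problem for
circles, which goes back to Khovanskii, in all dimensions: the geodesics are
circles in suitable charts if and only if the metric is flat or locally
symmetric of rank one. Thus the real, complex, quaternionic and octonionic
space forms are the only solutions. This follows from a theorem on immersions
into projective spaces which take geodesics to plane curves. We also determine,
in all dimensions, the smooth mappings of rank at least two which take lines to
circles.
\end{abstract}

\maketitle

\frenchspacing

Mappings which take geodesics to curves of a prescribed kind have a long
history. If the prescribed curves are straight lines, then the metric has
constant curvature \cite{B}. Curves adapted to a complex or quaternionic
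structure lead to the theory of planar curves and mappings, see \cite{Mi}.
Hrdina and Slov\'ak \cite{HS} developed this theory for general bundles of
affinors, and they showed that the $\bh$--planar curves determine an almost
quaternionic structure in dimensions at least eight. In all these works, the
complex or quaternionic structure is a part of the data.

Circles need no such structure. Khovanskii \cite{K} proved that a metric on a
plane domain whose geodesics are circles has constant curvature, and he found
all local diffeomorphisms of the plane taking lines to circles. Izadi \cite{I}
extended this to dimension three. Timorin discovered that complex numbers and
quaternions enter in dimension four. There he classified the K\"ahler metrics
whose geodesics are circles \cite{T1} and the diffeomorphisms taking lines to
circles \cite{T3}. In arbitrary dimensions, he related the mappings which take
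the lines through one point to circles with the quadratic mappings between
spheres \cite{T2}. To our knowledge, the problem has remained open for metrics
in all dimensions $n\ge4$, and for diffeomorphisms in all dimensions $n\ge 5$.
Closely related are the classification of isometric immersions with planar
geodesics by Little \cite{L} and Sakamoto \cite{S}, and the classification of
the mappings from $\br P^2$ to $\br P^3$ taking lines to plane curves \cite{PT}.

In this paper we solve both problems, in all dimensions and codimensions. The
main result, Theorem \ref{main}, says that a Riemannian manifold admits charts
in which the geodesics are circles if and only if it is locally two--point
homogeneous. So the complex, quaternionic and octonionic structures need not be
assumed, since the circles force them. We deduce this from Theorem
\ref{planar}, a projective version of the theorem of Little and Sakamoto in
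which the immersion is not required to respect the metric. Finally, Theorem
\ref{lines} shows that a mapping of rank at least two taking lines to circles
comes either from a quadratic mapping between spheres, or from a central
projection of a sphere.

\section{Background on the two--point homogeneous spaces}\label{s1}

All manifolds and mappings are smooth. Throughout, $(M,g)$ is a connected
Riemannian manifold of dimension $n\ge2$ and $\nabla$ is its Levi--Civita
connection. We write $R_v=R(\cdot,v)v$ for the Jacobi operator, so that the
Jacobi equation reads $J''+R_vJ=0$.

We view the sphere $S^N$ as the projectivized null cone of the Minkowski space
$\br^{N+1,1}$. The Euclidean space $\br^N$ is embedded in $S^N$ by
$w\mapsto[1:w:|w|^2]$. The circles are the sections of $S^N$ by projective
planes, and so the straight lines in $\br^N$ count as circles.

\begin{definition}
A mapping $\Phi:M\to S^N$ is called circular if it maps each geodesic segment
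into a circle.
\end{definition}

No condition is imposed on the parametrization of the circles, and $\Phi$ need
not be isometric or conformal.

\subsection{The Veronese embeddings}\label{veronese}
We call $M$ {\em locally two--point homogeneous} if it is flat or locally
isometric to a symmetric space of rank one. Apart from the spaces of constant
curvature, the models are the projective and hyperbolic spaces $\bk P^k$ and
$\bk H^k$, with $\bk=\bc,\bh$ and $k\ge2$, or $\bk=\bo$ and $k=2$. Let us
recall their standard description, see \cite{Be, Mo, Tai}.

Put $\ep=1$ in the projective case and $\ep=-1$ in the hyperbolic one. The model
$X$ consists of the Hermitian matrices
$$
P=(z_i\bar z_j)\in\Herm_{k+1}(\bk),\qquad
|z_0|^2+\ep\bigl(|z_1|^2+\dots+|z_k|^2\bigr)=1,
$$
where $z_0$ is taken real if $\bk=\bo$. These matrices span
$\Herm_{k+1}(\bk)$. The group of motions acts linearly on $\Herm_{k+1}(\bk)$,
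and transitively on the unit tangent vectors of $X$.

Each tangent vector $v\neq0$ is tangent to a unique {\em $\bk$--line}, a totally
geodesic copy of $\bk P^1$ or $\bk H^1$. We write $\bk v$ for its tangent
space. We scale the metric so that, for unit vectors $v$, the operator $R_v$
equals $4\ep$ on $\bk v\cap v^\perp$ and $\ep$ on $(\bk v)^\perp$. Then
$z=(\cos t,\sin t,0,\dots,0)$, or its hyperbolic analogue, defines a unit speed
geodesic. Therefore
\begin{equation}\label{eP}
P'''+4\ep P'=0
\end{equation}
along all unit speed geodesics of $X$.

\subsection{The affine charts}\label{charts}
Consider the chart $w=(w_1,\dots,w_k)\in\bk^k$, $w_j=P_{j0}/P_{00}$, on the set
where $P_{00}\ne0$. Then
$$
[1:w:|w|^2]=[P_{00}:P_{10}:\dots:P_{k0}:P_{11}+\dots+P_{kk}]
$$
is a linear projection of $P$. By \eqref{eP}, the values of $P$ along a geodesic
span a space of dimension three. Hence this chart is circular.

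For $\bk=\bh$, the chart maps the quaternionic lines to affine quaternionic
lines, and so the geodesics become $\bh$--planar curves of the flat space in the
sense of \cite{HS}. The spaces of constant curvature have circular charts too,
namely those of Beltrami.

\subsection{A third order equation}\label{third}
For $\ka\in\br$, let $\cv_\ka$ be the space of functions $f$ which satisfy
\begin{equation}\label{eK}
f'''+\ka f'=0
\end{equation}
along all unit speed geodesics in a given connected open subset of $M$. Such a
function is determined by its two--jet at one point.

Equation \eqref{eK} is the totally symmetric part of the equation studied by
Tanno \cite{Tan} and Gallot \cite{G}. The solutions of their stronger equation
correspond to parallel symmetric tensors on a cone, and so they can be
multiplied. An essential point below is that a product survives on $\cv_\ka$.

\section{Immersions with planar images of geodesics}\label{s2}

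Let $V$ be a real vector space, $\Phi:M\to P(V)$ a mapping, and $F$ a local lift
of $\Phi$ to $V\setminus\{0\}$. For $v\in T_xM$, we denote by $F'(v)$, $F''(v)$,
$F'''(v)$ the derivatives of $F$ along the geodesic with initial velocity $v$.
They are homogeneous polynomials in $v$ of degrees one, two and three. We
identify symmetric tensors with polynomials, so that $h(v)=h(v,v)$, and a prime
always means the derivative along the geodesic.

A covector $\xi\in V^*$ is {\em tangent at $x$} if it annihilates $F(x)$ and
$dF(T_xM)$. Then $h_\xi=\xi\circ F''$ is a quadratic form on $T_xM$, the second
fundamental form in the direction $\xi$.

\begin{definition}
The mapping $\Phi$ is called planar if it maps each geodesic segment into a
projective plane. An immersion $\Phi$ is called nondegenerate if at each point
some of the forms $h_\xi$ is nondegenerate, and definite in the case $n=2$.
\end{definition}

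Notice that such a form $h_\xi$ is an irreducible real polynomial.

\begin{theorem}\label{planar}
Let $\Phi:M\to P(V)$ be a nondegenerate planar immersion which satisfies one of
the following conditions:
\begin{enumerate}
\item[(a)] each geodesic segment is mapped into a conic;
\item[(b)] no nonempty open subset of $M$ is mapped into a projective subspace
of dimension $n+1$.
\end{enumerate}
Then $M$ is locally two--point homogeneous. If its curvature is not constant,
then locally $\Phi=[L\circ P]$, where $P$ is the Veronese embedding from
\ref{veronese} and $L:\Herm_{k+1}(\bk)\to V$ is linear.
\end{theorem}

We shall see in \ref{final} that neither the nondegeneracy nor the alternative
(a), (b) can be omitted.

The proof has three steps. First, we turn planarity into a linear differential
equation for $F$ with tensorial coefficients. Next, the integrability conditions
reduce this equation to \eqref{eK}. Finally, we recover the metric from the
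space $\cv_\ka$.

The first step is algebraic. It plays the role of the algebraic lemma on planar
mappings in \cite[Section 2]{HS}. In the case of circles, the divisibility
argument is due to Timorin \cite{T2}.

\begin{lemma}\label{alg}
Let $a,A,C:T\to W$ be homogeneous polynomial mappings of degrees $1,2,3$ between
real vector spaces, such that $a\wedge A\wedge C=0$ and $a$ has rank at least
two. Suppose that $\xi\in W^*$ satisfies $\xi\circ a=0$ and that $h=\xi\circ A$
is irreducible.
\begin{enumerate}
\item If $h$ does not divide $a\wedge A$, then $C=\al A+\be a$ for unique
polynomials $\al$, $\be$ of degrees one and two.
\item If $h$ divides $a\wedge A$, and $a(v)\wedge A(v,w)=0$ for all $v\in T$ and
$w\in\ker a$, then $A=\ell a+h\nu$ for a unique linear form $\ell$ and a unique
vector $\nu\in W$. Moreover $\xi(\nu)=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The contraction of $a\wedge A$ with $\xi$ is $-ha$, and the components of $a$
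are coprime. So in the first case the components of $a\wedge A$ are coprime as
well. We have $C=\al A+\be a$ with unique rational functions $\al$, $\be$. Since
$\al\,a\wedge A=a\wedge C$ and $\be\,a\wedge A=C\wedge A$, they are polynomials.

In the second case, write $a\wedge A=h\eta$ with $\eta$ linear. By assumption,
$a\wedge A$ is invariant under translations by $\ker a$. The same then holds for
$h$ and $\eta$. Now $a\wedge\eta=0$, and the Koszul complex of the exterior
multiplication by $a$, over the polynomials on $T/\ker a$, is exact in positive
polynomial degrees. Hence $\eta=a\wedge\nu$ for some $\nu\in W$. Thus
$a\wedge(A-h\nu)=0$, and $A-h\nu=\ell a$ with $\ell$ linear. Uniqueness holds
because $h$ divides $\ell a$ only if $\ell=0$. Applying $\xi$ gives
$\xi(\nu)=1$.
\end{proof}

We apply the lemma with $T=T_xM$ and $W=V/\br F(x)$, where $a$, $A$, $C$ are the
classes of $F'$, $F''$, $F'''$. The coefficients solve linear systems with
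injective matrices. Hence they are smooth in $x$ on any open set where one of
the two cases occurs, provided that $\xi$ is chosen smoothly. The second case
has a simple geometric meaning.

\begin{lemma}\label{central}
Let $\Phi$ be planar of rank at least two, and suppose that
$$
F''=\ell F'+h\nu+\mu F
$$
with smooth coefficients, where $h=h_\xi\neq0$ and $\xi(\nu)=1$ for a field
$\xi$ of tangent covectors. Then there is locally a constant vector $o\in V$
such that the class $G$ of $F$ in $V/\br o$ satisfies
$G''=\ell G'+\tilde\mu G$, and $[G]$ has the same rank as $\Phi$.
\end{lemma}

\begin{proof}
We have $F'''(v)\equiv h(v)\,d\nu(v)$ modulo $F$, $F'(v)$ and $\nu$. If
$h(v)\ne0$, these three vectors span the osculating plane, and planarity shows
that $d\nu(v)$ is a combination of them. As $dF$ has rank at least two modulo
$F$ and $\nu$, it follows that $d\nu\equiv b\,dF$ modulo $F$ and $\nu$, for a
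function $b$.

Thus $o=\nu-bF$ satisfies $do=\rho\,o+\sigma F$ for some one--forms $\rho$,
$\sigma$. The exterior derivative gives $\sigma\wedge dF\equiv0$ modulo $F$ and
$o$, whence $\sigma=0$. So the line $\br o$ is constant. The equation for $G$
follows, and the rank is preserved because $\xi(o)=1$.
\end{proof}

\subsection{The differential equation}\label{equation}
In the first case of Lemma \ref{alg} we obtain
$F'''=\al F''+\be F'+\ga F$, with symmetric tensor fields $\al$, $\be$, $\ga$.
Let us replace $d$ by $D=d-\frac13\al$, and write $\om=-\frac13d\al$ for the
curvature of $D$. Let $f$ be the restriction of $F$ to a geodesic with velocity
$v$, and let $f',f'',f'''$ be its $D$--derivatives. With new tensor fields $\be$
and $\ga$, the equation becomes
\begin{equation}\label{eE}
f'''=\be(v)f'+\ga(v)f.
\end{equation}
If $\om=0$, we may rescale $F$ locally so that $D=d$.

We shall use the cubic form and the symmetric endomorphism
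$$
\zeta=\ga-\tfrac12\be',\qquad S=4R_v+\be(v)\id.
$$
The form $\zeta$ is the classical invariant which detects conics \cite{W}:
{\em if $f,f',f''$ are independent and $[f]$ lies on a conic, then
$\zeta(v)=0$.}

Indeed, rescale $f$ along the geodesic so that the primes are ordinary
derivatives. Let $q\ne0$ be the equation of the conic. Differentiating
$q(f,f)=0$ and using \eqref{eE}, we find that $q(f,f')=q(f',f'')=0$, that
$c=q(f',f')=-q(f,f'')$ is constant, and that $q(f'',f'')=-\be c$. Thus $c\ne0$,
and one more derivative gives $\be'=2\ga$.

\begin{lemma}\label{integr}
Let $F$ satisfy \eqref{eE}. Along a geodesic, consider $E=DF$ as a linear
mapping on the parallel vector fields $w$. Then
\begin{gather}
3E''w=E(R_v+\be(v))w+(2\be+3\om)(v,w)f'+\sigma_1f,\label{eA}\\
4E'Sw+ES'w+6\zeta(v)Ew=4(\be-3\om)(v,w)f''+\tau(v,w)f'+\sigma_2f,\label{eI}
\end{gather}
where $\tau$, $\sigma_1$, $\sigma_2$ are polynomial in $v$ and linear in $w$. If
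$D=d$, then
\begin{equation}\label{etau}
\tau(v,w)=4(\nabla_v\be)(v,w)-6(\nabla_w\be)(v)+6\ga(v,v,w),
\end{equation}
and if moreover $\ga=0$, then $\sigma_1=\sigma_2=0$.
\end{lemma}

\begin{proof}
Consider a variation through geodesics, with parameter $s$ and Jacobi field $J$.
Put $u=D_sf=EJ$ and $\varpi=\om(v,J)$. Since $D_sD_t=D_tD_s-\varpi$, the
derivative of \eqref{eE} with respect to $s$ is
$$
u'''-\be u'-\ga u=3\varpi f''+(3\varpi'+\partial_s\be)f'
+(\varpi''-\be\varpi+\partial_s\ga)f .
$$
Here $\partial_s\be=(\nabla_J\be)(v)+2\be(v,J')$ and
$\partial_s\ga=(\nabla_J\ga)(v)+3\ga(v,v,J')$. By the Jacobi equation,
$$
u'''=(E'''-3E'R_v-ER_v')J+(3E''-ER_v)J'.
$$
The values of $J$ and $J'$ at a point are arbitrary. The terms with $J'$ give
\eqref{eA}, and those with $J$ give
\begin{equation}\label{eB}
(E'''-3E'R_v-ER_v'-\be E'-\ga E)w=3\om(v,w)f''+c_1f'+c_2f.
\end{equation}
For $D=d$ we have $\sigma_1=3\ga(v,v,w)$, $c_1=(\nabla_w\be)(v)$ and
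$c_2=(\nabla_w\ga)(v)$. Twice the derivative of \eqref{eA} minus six times
\eqref{eB} is \eqref{eI}, with the stated coefficients.
\end{proof}

We are ready for the second step.

\begin{proposition}\label{reduce}
Let $\Phi$ be an immersion whose lift satisfies \eqref{eE}. Suppose that at each
point there is a nondegenerate irreducible form $h=h_\xi$ which does not divide
$a\wedge A$. Assume further that either {\rm(a)} $\zeta=0$, or {\rm(b)} at each
point some form $h_2=h_{\xi_2}$ is not a multiple of $h$. Then $\om=0$ and,
after a local rescaling, the components of $F$ belong to $\cv_\ka$ for a
constant $\ka$.
\end{proposition}

\begin{proof}
Define the endomorphisms $H$ and $K$ by $g(Hv,w)=h(v,w)$ and
$g(Kv,w)=(\be-3\om)(v,w)$. At the given point, $\xi$ annihilates $f$, $f'$ and
$E$, while $\xi(E'w)=h(v,w)$ and $\xi(f'')=h(v)$. We apply $\xi$ to \eqref{eI}.
Since $S$ is symmetric, we get
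\begin{equation}\label{eH}
SHv=h(v)Kv.
\end{equation}
This holds for all tangent covectors, whether $h_\xi$ is degenerate or not.

\claim1 {\em We have $\om=0$, and $K$ commutes with $H$.}

Let $v$ be an eigenvector of $H$. As $Sv=\be(v)v$ and $h(v)\ne0$, equation
\eqref{eH} shows that $v$ is an eigenvector of $K$. So $K$ is diagonal in an
orthonormal eigenbasis of $H$. In particular $K$ is symmetric, which means
$\om=0$.

From now on $D=d$. At the given point, $\xi$ also annihilates $E''$ and $f'''$,
by \eqref{eA} and \eqref{eE}. Hence, differentiating \eqref{eI} along the
geodesic and then applying $\xi$, we obtain
\begin{equation}\label{eH2}
g\bigl(5S'Hv+6\zeta(v)Hv,\,w\bigr)=h(v)\bigl(4(\nabla_v\be)(v,w)+\tau(v,w)\bigr).
\end{equation}
This identity, too, holds for all tangent covectors.

\claim2 {\em We have $\be=\la g$ for a function $\la$.}

It suffices to show that $h$ divides the quadratic form $\be(v,Hv)=g(HKv,v)$.
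Indeed, $HK$ is symmetric, so this gives $HK=\la H$, and $H$ is invertible.

In case (a), the polynomials $SHv$ and $S'Hv$ are divisible by $h$, by
\eqref{eH} and \eqref{eH2}. Put $w=Hv$ in \eqref{eI} and multiply by
$F\wedge F'$. We see that $h$ divides $\be(v,Hv)\,a\wedge A$. Since $h$ is prime
and does not divide $a\wedge A$, it divides $\be(v,Hv)$.

In case (b), equation \eqref{eH} and the symmetry of $S$ give
$$
h(v)\,\be(v,H_2v)=g(SHv,H_2v)=h_2(v)\,\be(v,Hv),
$$
and $h$ does not divide $h_2$. This proves Claim 2.

\claim3 {\em We have $\zeta=0$, and $\la$ is locally constant.}

For $v\ne0$, let $y=Hv-h(v)|v|^{-2}v$ be the component of $Hv$ orthogonal to
$v$. By \eqref{eH} and Claim 2, $Sy=0$. Put $w=y$ in \eqref{eI}. As $\Phi$ is an
immersion, $S'y+6\zeta(v)y$ must be a multiple of $v$. But $S'$ preserves
$v^\perp$ and $\br v$, and so $S'y=-6\zeta(v)y$. Now \eqref{eH2} reads
\begin{equation}\label{eZ}
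-24\,\zeta(v)\,g(y,w)=h(v)\,\tau(v,w)\qquad\text{for all } w\perp v.
\end{equation}

In case (b), the same equation holds for $h_2$. Eliminating $\tau$, we find
$\zeta(v)\bigl(h_2(v)Hv-h(v)H_2v\bigr)=0$. The vector in the bracket is the
gradient of the nonconstant function $h/h_2$, multiplied by $\frac12h_2^2$.
Therefore $\zeta=0$ in both cases.

Thus $\ga(v)=\frac12d\la(v)|v|^2$, and \eqref{etau} gives
$\tau(v,w)=-5|v|^2d\la(w)$ for $w\perp v$. By \eqref{eZ}, $d\la=0$. This proves
Claim 3, and \eqref{eE} is now \eqref{eK} with $\ka=-\la$.
\end{proof}

The third step does not refer to the immersion any more.

\begin{proposition}\label{symm}
Let $U\subset M$ be a convex open set. Suppose that for each $p\in U$ there is a
function $f\in\cv_\ka$ on $U$ with $f(p)=0$, $df_p=0$ and nondegenerate Hessian
at $p$. Then $U$ is locally two--point homogeneous, and for unit vectors $v$ the
eigenvalues of $R_v$ on $v^\perp$ belong to $\{\ka/4,\ka\}$.
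\end{proposition}

\begin{proof}
Let $f\in\cv_\ka$. Along a unit speed geodesic, let $e$ be the component of the
gradient of $f$ orthogonal to $v$. Lemma \ref{integr} applies to $f$, with
$D=d$, $\be=-\ka g$, $\ga=0$ and $S=4R_v-\ka$. For $w\perp v$ it gives
\begin{equation}\label{ee}
12e''=(S-3\ka)e,\qquad 4Se'+S'e=0.
\end{equation}

\claim1 {\em The space $\cv_\ka$ is closed under the product}
$$
f_1\circ f_2=g(df_1,df_2)+\ka f_1f_2.
$$

By polarization, it is enough to consider $f\circ f=|e|^2+(f')^2+\ka f^2$. The
function $c=f''+\ka f$ is constant along the geodesic. Thus $(f')^2+\ka f^2$
differs from $2cf$ by a constant, and so it solves \eqref{eK}. For $Z=|e|^2$,
the first equation in \eqref{ee} gives
$Z''=2|e'|^2+\frac16g(Se,e)-\frac\ka2Z$, and then
$$
Z'''+\ka Z'=\tfrac16\,g(4Se'+S'e,\,e).
$$
This vanishes by the second equation in \eqref{ee}.

\claim2 {\em Let $\varphi(t)$ be the solution of \eqref{eK} with
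$\varphi(0)=\varphi'(0)=0$ and $\varphi''(0)=1$. Then
$\rho_p=\varphi(\operatorname{dist}(p,\cdot))$ belongs to $\cv_\ka$ for each
$p\in U$.}

Consider the functions in $\cv_\ka$ with zero one--jet at $p$, and view their
Hessians as symmetric endomorphisms of $T_pM$. If $f_1$ and $f_2$ have the
Hessians $H_1$ and $H_2$, then $f_1\circ f_2$ has zero one--jet and the Hessian
$H_1H_2+H_2H_1$. By assumption, one of the Hessians is invertible. All its
positive powers are Hessians again, and so is the identity, by the
Cayley--Hamilton theorem. The corresponding function equals $\varphi(t)$ on each
unit speed geodesic starting at $p$. This proves Claim 2.

As $\varphi$ is even, $\rho_p(x)$ is smooth in both $p$ and $x$. We may
therefore differentiate with respect to $p$ in a direction $u\in T_pM$. By the
first variation formula, the function
$$
f(\exp_p tv)=\varphi'(t)\,g(u,v),\qquad |v|=1,
$$
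belongs to $\cv_\ka$. Its gradient at $p$ is $u$, and its Hessian at $p$ is
zero. For $u\perp v$, the second equation in \eqref{ee} now gives $S'u=0$. Thus
$(\nabla_vR)(\cdot,v)v=0$ for all $v$. It is classical that this implies
$\nabla R=0$, see \cite{Be}.

So $S$ is parallel along the geodesics, and \eqref{ee} yields $Se'=0$. Hence
$Se''=0$, that is, $S(S-3\ka)e=0$. The value of $e$ at a point is arbitrary, and
so the eigenvalues of $R_v=\frac14(S+\ka)$ on $v^\perp$ belong to
$\{\ka/4,\ka\}$. If $\ka=0$, the metric is flat. Otherwise it is locally
symmetric and no sectional curvature vanishes, so the rank is one.
\end{proof}

\subsection{Proof of Theorem \ref{planar}}
We work locally, and we choose a smooth field $\xi$ of tangent covectors such
that $h=h_\xi$ is nondegenerate and irreducible. The points where $h$ divides
$a\wedge A$ form a closed set.

On the interior of this set, Lemmas \ref{alg} and \ref{central} provide a
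mapping $[G]$ of rank $n$ which takes geodesics to lines. The equation for $G$
shows that the span of $G$ and $dG$ is locally constant. So $[G]$ is a local
diffeomorphism into a projective space of dimension $n$, and the curvature is
locally constant there by Beltrami's theorem.

On the complement, $F$ satisfies \eqref{eE}. Condition (a) gives $\zeta=0$, as
we saw in \ref{equation}. Condition (b) implies that the forms $h_\xi$ span a
space of dimension at least two at the points of an open dense set. This is a
classical observation of C.~Segre. Indeed, suppose that
$\nabla^2F\equiv h\nu$ modulo $F$ and $dF$ on an open set. The symmetry of the
third derivatives gives $h(v,w)\,d\nu(u)\equiv h(u,w)\,d\nu(v)$ modulo $F$,
$dF$ and $\nu$. Hence $d\nu\equiv0$, and the $(n+2)$--dimensional span of $F$,
$dF$ and $\nu$ is locally constant, contrary to (b).

Thus Proposition \ref{reduce} applies on an open dense subset of the complement.
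So does Proposition \ref{symm}, with the functions $f=\xi(p)\circ F$.
Altogether, $M$ is locally two--point homogeneous near each point of an open
dense subset. By continuity, $\nabla R=0$ everywhere. Since $M$ is connected,
the same local model serves for all of $M$.

Now suppose that the model is one of the spaces $X$ from \ref{veronese}. Then
Proposition \ref{reduce} applies on an open dense set, and $\ka=4\ep$ by
Proposition \ref{symm}. On this set $\xi\circ F'''=\al h$. Hence $\al$ extends
smoothly to all points, and $d\al=0$ by continuity. After a local rescaling of
$F$ we have $\al=0$. Then \eqref{eK} holds for $F$ on a dense set, and so
everywhere.

It remains to show that $\cv_{4\ep}$ consists of the linear functions of $P$.
These are solutions by \eqref{eP}, and they form a space of dimension
$$
\dim\Herm_{k+1}(\bk)=1+n+\dim\Herm_k(\bk).
$$
On the other hand, the image of $S$ on $v^\perp$ is $\bk v\cap v^\perp$. So the
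equation $Se'=0$ says that the Hessian of any solution restricts to a multiple
of $g$ on each subspace $\bk v$. For $\bk=\bc,\bh$, the quadratic forms with
this property are just the Hermitian ones.

For $\bk=\bo$, they form a proper $\operatorname{Spin}(9)$--submodule of
$S^2\br^{16}$, whose irreducible summands have dimensions $1$, $9$ and $126$.
This submodule contains the ten--dimensional submodule formed by the Hessians of
those linear functions of $P$ which have zero one--jet. So it has dimension
$10=\dim\Herm_2(\bo)$.

In all cases, the two--jets of solutions form a space of dimension at most
$\dim\Herm_{k+1}(\bk)$, and the proof is complete. \qed

\section{Results on circular mappings}\label{s3}

We can now state the analogue of Beltrami's theorem for circles.

\begin{theorem}\label{main}
For a connected Riemannian manifold $M$ of dimension $n\ge2$, the following
conditions are equivalent:
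\begin{enumerate}
\item each point lies in a chart in which all geodesics are arcs of circles or
straight lines;
\item each point has a neighborhood with a circular immersion into some sphere
$S^N$;
\item $M$ is flat or locally isometric to a symmetric space of rank one.
\end{enumerate}
If these conditions hold and the curvature is not constant, then the circular
immersions are locally exactly the immersions $[L\circ P]$, where
$L:\Herm_{k+1}(\bk)\to\br^{N+1,1}$ is linear and $L\circ P$ is null.
\end{theorem}

\begin{proof}
Clearly (1) implies (2), and (3) implies (1) by \ref{charts}. Let $\Phi$ be a
circular immersion with a null lift $F$. The covector
$\xi=-\langle F(x),\cdot\rangle$ is tangent at $x$, and
$h_\xi=\langle F',F'\rangle$ is positive definite. Thus $\Phi$ is a
nondegenerate planar immersion satisfying condition (a) of Theorem \ref{planar}.
That theorem gives (3) and the form of $\Phi$. Conversely, $[L\circ P]$ is
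circular by \eqref{eP} whenever $L\circ P$ is null.
\end{proof}

In particular, the circles respect the complex, quaternionic or octonionic
structure.

\begin{corollary}
Let $\Phi:M\to S^N$ be a circular immersion.
\begin{enumerate}
\item If the curvature is not constant, then $\Phi$ maps each $\bk$--line
conformally into a round sphere of dimension $\dim_\br\bk$.
\item If $M$ is K\"ahler, then its holomorphic sectional curvature is constant.
\item If $M$ is quaternionic K\"ahler of dimension $4k\ge8$ and not flat, then
it is locally $\bh P^k$ or $\bh H^k$, and $\Phi$ maps each $\bh$--planar curve
into a round four--sphere.
\end{enumerate}
\end{corollary}

\begin{proof}
Up to a motion, a $\bk$--line consists of matrices in $\Herm_2(\bk)$, and they
generate an open part of the null cone of the determinant. The pullback of the
Minkowski form by $L$ vanishes there, and so it is a multiple of the
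determinant. The multiple is nonzero because $\Phi$ is an immersion. This proves
(1). The remaining statements follow by inspecting the holonomy groups of the
spaces of rank one, since the $\bh$--planar curves in $\bh P^k$ and $\bh H^k$
are the regular curves lying in quaternionic lines.
\end{proof}

The circular mappings of the spaces of constant curvature remain to be
described. In a Beltrami chart, they are the mappings which take lines to
circles. Here we can also allow mappings which are not immersions, such as the
Hopf fibrations.

\begin{theorem}\label{lines}
Let $U\subset\br^m\subset\br P^m$ be open and connected. A mapping
$\Phi:U\to S^N$ of rank at least two at each point takes all line segments into
circles if and only if it is of one of the following two types.
\begin{enumerate}
\item $\Phi$ is the composition of a linear projection
$\br P^m\dashrightarrow\br P^r$ with a mapping $\br P^r\to S^N$ induced by a
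homogeneous quadratic mapping of spheres $S^r\to S^N$.
\item $\Phi$ takes values in a round sphere $S^r\subset S^N$, and there is a
point $o$ in the projective span of $S^r$ such that $\Phi$, followed by the
central projection from $o$, agrees with a linear projection
$\br P^m\dashrightarrow\br P^r$ wherever both are defined.
\end{enumerate}
\end{theorem}

\begin{proof}
Both types obviously map each line into a plane. Conversely, let $F$ be a null
lift of a mapping which takes segments into circles. The form
$h=\langle F',F'\rangle=-\langle F,F''\rangle$ is semidefinite of rank at least
two, hence irreducible, and its kernel is $\ker a$.

\claim1 {\em Equation \eqref{eE} holds on $U$ with $\zeta=0$, and $Dh(v,v,v)=0$.}

For $h(v)\ne0$, the vectors $F,F',F''$ are independent and
$F'''=\al F''+\be F'+\ga F$. Pairing with $F$ gives
$\al=3\langle F',F''\rangle/h$. At the points where $h$ does not divide
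$a\wedge A$, this is a linear form by Lemma \ref{alg}. At the other points, $h$
divides $F\wedge F'\wedge F''$, and the contraction with $F'$ shows that $h$
divides $\langle F',F''\rangle$. So $\al$ is a smooth one--form.

Now pass to $D=d-\frac13\al$. Then $\langle f',f''\rangle=0$, so that
$h(v)=\langle f',f'\rangle$ has zero $D$--derivative, and the new coefficient
$\be$ equals $-\langle f'',f''\rangle/h$. This is a quadratic form, either by
Lemma \ref{alg} or by the contraction of $f\wedge f'\wedge f''$ with $f''$.
Finally, $\ga=\frac12\be'$ because circles are conics. This proves Claim 1.

As the connection is flat, $S=\be(v)\id$. Pairing \eqref{eI} with $F$, we get
$$
\be(v)h(v,w)=(\be-3\om)(v,w)\,h(v).
$$
Since $h$ is irreducible, it follows that $\be=bh$ for a function $b$, and then
$\om=0$. We rescale $F$ locally so that $D=d$.

Suppose that $b$ vanishes identically. Then $F'''=0$, and since $U$ is
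connected, $\Phi=[Q]$ for a single null quadratic mapping $Q=(q_0,\dots,q_{N+1})$
on $\br^{m+1}$. In orthonormal coordinates, $q_0^2=q_1^2+\dots+q_{N+1}^2$. If
$q_0$ were indefinite, then all $q_i$ would vanish on its null cone and $\Phi$
would be constant. So $q_0$ is semidefinite. The inequalities $|q_i|\le|q_0|$
show that all $q_i$ descend to $\br^{m+1}/\ker q_0$. This is type (1).

\claim2 {\em If $b\neq0$ at some point, then $\Phi$ is of type {\rm(2)} near
this point.}

We have $S'=db(v)h(v)\id$. Taken modulo $F$ and multiplied by $a(v)$, equation
\eqref{eI} becomes
$$
4b\bigl(h(v)\,a(v)\wedge A(v,w)-h(v,w)\,a(v)\wedge A(v)\bigr)
+db(v)h(v)\,a(v)\wedge a(w)=0.
$$
Thus the assumptions of Lemma \ref{alg}(2) hold. Lemma \ref{central} gives a
constant vector $o$ such that the class $G$ of $F$ modulo $o$ satisfies
$G''=\ell G'+\tilde\mu G$.

In terms of $\tilde D=d-\frac12\ell$, this means that
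$\tilde D_v\tilde D_wG=B(v,w)G$ for constant vector fields $v,w$. The curvature
of $\tilde D$ is $\tilde\om(v,w)=B(v,w)-B(w,v)$. Commuting the third
derivatives, we find
$$
B(v,v)\tilde D_wG-B(w,v)\tilde D_vG\equiv\tilde\om(w,v)\tilde D_vG
\quad\text{modulo } G.
$$
The rank of $[G]$ is at least two. Hence $B(v,v)=0$ and $B=-\tilde\om=-2B$, so
that $B=0$ and $\tilde\om=0$. After a rescaling, $G$ is therefore the
restriction of a linear mapping $\Lambda$ defined on $\br^{m+1}$, of rank
$r+1\ge3$. Let $W\subset\br^{N+1,1}$ be the preimage of the image of $\Lambda$.
Then $\Phi$ has rank $r$ and takes values in $S^N\cap P(W)$, which is a round
$r$--sphere. This proves Claim 2.

Finally, let $U_1$ be the interior of the set where $F\in W$ and
$G\wedge\Lambda=0$. Consider a ball in $U$ which meets $U_1$, and a point $y$ of
this ball with $\Lambda(y)\ne0$. For generic $z\in U_1$ in the ball, the image
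of the segment from $z$ to $y$ has a nonconstant arc in the plane spanned by
$o$, $\Lambda(y)$ and $\Lambda(z)$. The whole circle then lies in this plane,
and so $G(y)$ is a combination of $\Lambda(y)$ and $\Lambda(z)$. Varying $z$, we
see that $G(y)\in\br\Lambda(y)$. By continuity, the whole ball lies in $U_1$.
Hence $U_1=U$.
\end{proof}

\subsection{Final remarks}\label{final}
The nondegeneracy in Theorem \ref{planar} is necessary. For $k\ge2$, consider
the quotient metric on $(\bc^{k+1}\setminus\{0\})/U(1)$ and the immersion
$[1:z\bar z^T]$. The geodesics are images of horizontal straight lines, so they
are mapped into conics, and condition (b) holds as well. However, this metric is
a cone over $\bc P^k$, and it has both flat and nonflat tangent planes.

Nor can we omit both (a) and (b). For $n\geq3$, consider the nonflat cone metric
$9\,d\rho^2+\rho^2g_{S^{n-1}}$ on $\br^n\setminus\{0\}$, where $\rho=|x|$, and
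the nondegenerate hypersurface $x\mapsto(x,\rho^{-2})$. Each geodesic lies in a
plane through the origin. Unless it is radial, it has the equation
$\rho\cos(\theta/3)=c$ in suitable polar coordinates. Then
$\rho\cos\theta=4c^3\rho^{-2}-3c$, and so the immersion is planar.

Theorems \ref{main} and \ref{lines} determine the metrics completely, and they
reduce the mappings to identities $q_0^2=q_1^2+\dots+q_{N+1}^2$ for quadratic or
Hermitian forms. We do not attempt to list these identities. That is an
algebraic question which contains the Hurwitz problem on sums of squares, see
\cite{Y}.

Two geometric questions are left open. One may replace the Levi--Civita
connection by an arbitrary projective structure; Lemmas \ref{alg} and
\ref{integr} still apply, but the product on $\cv_\ka$ is lost. One may also
replace the round sphere by a curved conformal manifold, and ask for the metrics
whose geodesics are its conformal circles.

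\end{document}
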